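\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\Jsp}{J_{\rm sp}}
\newcommand{\Gp}{G_{\parallel}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}

\title{The special surface transition of the Ising model:\\
The crossover exponent above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nearest neighbor Ising model in a half-space of $\Z^d$, with coupling $K$ in the
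bulk and $J$ in the surface layer. For $K$ below the bulk critical value $K_c$, the surface has a
transition of its own at $J=J_c(K)$, and this line ends at the special point $(K_c,\Jsp)$. We
prove that, in every dimension $d\ge5$, the difference $J_c(K)-\Jsp$ is bounded above and below by
multiples of $(K_c-K)^{1/2}$. Thus the surface crossover exponent exists and equals $1/2$. We also
determine the surface susceptibilities up to constants, uniformly in the crossover from the
ordinary to the special transition, and we treat a defect plane in the same way.

The proof separates bulk and edge contributions to the correlation functions and controls the
latter by an approximate image rule. It is based on random currents and needs no small parameter.
\end{abstract}

\tableofcontents

\section{Introduction}

A ferromagnet with a free surface can order in more than one way. If the couplings in the surface
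are weak, the surface orders only when the bulk does; this is the \emph{ordinary} transition. If
they are strong, the surface orders first, on top of a bulk that is still paramagnetic; this is the
\emph{surface} transition. The two regimes meet at a multicritical point, called the \emph{special}
point. This picture goes back to mean field theory, series expansions and the renormalization group
\cite{BH74,LR75,BM77,D86}. Its mathematical study was started by Fr\"ohlich and Pfister
\cite{FP87}, but the neighborhood of the special point has remained poorly understood.

The standard model is the following. Let $\HH=\Z^{d-1}\times\{0,1,2,\dots\}$, and let
$L_z=\{x\in\Z^d:x_d=z\}$ be the layer at depth $z$. The spins $\sigma_x\in\{\pm1\}$, $x\in\HH$,
have formal Gibbs weight
\begin{equation}\label{model}
\exp\Big(\sum_{\{x,y\}:\,x\sim y}J_{xy}\sigma_x\sigma_y\Big),\qquad
J_{xy}=\begin{cases}J&\text{if }x,y\in L_0,\\ K&\text{otherwise},\end{cases}
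\end{equation}
where $x\sim y$ denotes nearest neighbors. We write $\av{\cdot}$ for the infinite volume state
obtained with free boundary conditions, and $G(x,y)=\av{\sigma_x\sigma_y}$. The two surface
susceptibilities are
\[
\chi_{11}(K,J)=\sum_{x\in L_0}G(0,x),\qquad \chi_1(K,J)=\sum_{x\in\HH}G(0,x).
\]
Let $K_c$ and $K_c'$ be the critical couplings of $\Z^d$ and $\Z^{d-1}$. For $K<K_c$ we set
\[
J_c(K)=\sup\{J:\chi_{11}(K,J)<\infty\},\qquad \Jsp=\lim_{K\uparrow K_c}J_c(K).
\]
By Griffiths' inequalities, $J_c$ is non-increasing and $K_c\le J_c(K)\le K'_c$, so the limit
exists.

Scaling theory predicts that $J_c(K)-\Jsp$ vanishes like $(K_c-K)^{\Phi}$. The \emph{crossover
exponent} $\Phi$ is a new exponent, which is not determined by the bulk ones, and its predicted
value for $d>4$ is $1/2$. Ge, Li, Mei and Xia \cite{GLMX26} have recently proved that the surface
transition is sharp. They list the shape of the critical line near the special point as an open
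problem for all $d\ge3$. We determine $\Phi$ for all $d\ge5$.

\paragraph{Main results}
We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants that depend only on
$d$.

\begin{theorem}\label{main}
Let $d\ge5$. Then $\Jsp>K_c$, and there is $K_*<K_c$ such that, for all $K\in[K_*,K_c)$,
\begin{equation}\label{main1}
J_c(K)-\Jsp\asymp (K_c-K)^{1/2}.
\end{equation}
For the same values of $K$ and all $0\le J\le\Jsp$,
\begin{equation}\label{main2}
\chi_{11}(K,J)\asymp\frac1{\Jsp-J+(K_c-K)^{1/2}},\qquad
\chi_1(K,J)\asymp\frac{\chi_{11}(K,J)}{(K_c-K)^{1/2}}.
\end{equation}
Finally, at the special point $(K_c,\Jsp)$,
\begin{equation}\label{main3}
G(0,x)\le C|x|^{2-d}\qquad\text{for all }x\in L_0\setminus\{0\}.
\end{equation}
\end{theorem}

By \eqref{main1}, for $J$ slightly above $\Jsp$ the surface becomes critical at a value of $K$
that lies below $K_c$ by an amount of order $(J-\Jsp)^2$. At $J=\Jsp$, \eqref{main2} gives the
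predicted special exponents $\gamma_{11}=1/2$ and $\gamma_1=1$. Letting $K\uparrow K_c$, it gives
$\chi_{11}(K_c,J)\asymp(\Jsp-J)^{-1}$.

The same proof applies to a defect plane, for which the corresponding predictions are in
\cite{BE81}.

\begin{theorem}\label{plane}
Let $d\ge5$, and replace $\HH$ by $\Z^d$ in all the definitions above. Then $\Jsp=K_c$, and
\eqref{main1}--\eqref{main3} hold. In particular, raising the couplings in one hyperplane to
$K_c+\delta$, with $\delta>0$ small, lowers the critical value of $K$ by an amount of order
$\delta^2$.
\end{theorem}

\paragraph{Method of proof, motivations and comparison with previous works}
The value $\Phi=1/2$ is a ratio of scaling dimensions. A change of $K$ is a mass term, of dimension
$2$. A change of $J$ is the same term summed over one coordinate less, and has dimension $1$.
Antinucci, Giuliani and Greenblatt \cite{AGG} turned this kind of counting into a method of proof,
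in their study of weakly perturbed planar Ising models on a cylinder. They split every kernel into
a bulk part and an edge part, and show that the dimension of the edge part is lower by one. The edge
term that survives this count is then removed by an approximate image rule, which makes the
propagator vanish at the boundary. We follow this scheme. Their implementation is a convergent
expansion around free fermions, which has no counterpart here, so we use correlation inequalities
in its place.

Let $\xi=(K_c-K)^{-1/2}$. We follow the effective surface mass $\nu=1/\chi_{11}$ and prove that, in
a suitable region,
\begin{equation}\label{flow}
-\partial_J\nu\asymp1,\qquad -\partial_K\nu\asymp\xi .
\end{equation}
The factor $\xi$ counts the layers that a surface perturbation reaches. Integrating \eqref{flow}
gives the theorem. There are three main steps.

First, we bound the two-point function of the homogeneous half-space by the image propagator plus
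an edge term, in which a potential $z^{2-d}$ is inserted at depth $z$. Between bulk propagators
this insertion would cost a factor $\xi$. The image propagator vanishes linearly at the mirror, so
the cost is instead $\sum_z z\cdot z^{2-d}$, which converges precisely when $d>4$.

Second, we prove that a surface perturbation does reach depth $\xi$, however close $J$ is to
$J_c(K)$. This excludes the possibility that a nearly critical surface decouples from the bulk. It
is a reversed Simon--Lieb inequality, whose loss is \emph{linear} in a single edge diagram
$\Theta$.

Third, we bound $\Theta$. The location of the special point is unknown, and the model is not
reflection positive in the normal direction. The infrared bound in the parallel directions only
says that the surface behaves no worse than a $(d-1)$-dimensional system, and for $d=5$ this leaves
$\Theta$ logarithmically divergent. Since the loss in the second step is linear, we obtain the
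second relation in \eqref{flow} up to logarithms. This improves the infrared bound by a power,
which in turn removes the logarithms.

Several tools come from earlier work. The bulk estimates are those of Duminil-Copin and Panis
\cite{DP25}. So is the idea of applying the Simon--Lieb inequality to the random set defined by a
folded current \cite{ADTW19}. Second moment estimates on current clusters are central in
\cite{AD21}, and a reversed Simon--Lieb inequality is used for spread-out percolation in
\cite{DP24}. Our lower bounds on derivatives use the Aizenman--Graham inequality \cite{AG83} and
the point splitting argument of \cite{A82,AN84}. Free boundaries of the high-dimensional model,
without enhanced couplings, were studied in \cite{CJN21}. We know of no earlier rigorous
determination of $\Phi$ for the model \eqref{model}, in any dimension.

\paragraph{Generalizations and perspectives}
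Our estimates hold up to constants. The ratio of the two sides of \eqref{main1} is expected to
converge, and we do not prove this. We also do not prove the lower bound that should match
\eqref{main3}. The cases $d=3,4$ remain open. For $d=4$ the sum $\sum_z z^{3-d}$ diverges, in
agreement with the logarithmic correction predicted there \cite{D86}.

\paragraph{Summary and roadmap}
\begin{itemize}
\item In Section \ref{sec2} we collect the known inequalities that we use, state the image rule,
and derive a priori bounds for the model \eqref{model}.
\item In Section \ref{sec3} we prove \eqref{flow}.
\item In Section \ref{sec4} we integrate it and prove the two theorems.
\item Appendix \ref{appA} contains the proof of the image rule.
\end{itemize}

\section{Random current representation and a priori bounds}\label{sec2}

From now on $d\ge5$, $K_c/2\le K<K_c$ and $K_c/2\le J\le K_c'$, unless stated otherwise. The
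positive constants $c,C$ depend only on $d$ and may change from line to line. We denote by $|x|$ the
$\ell^1$ norm and set $[x]=1+|x|$.

\subsection{Currents and correlation inequalities}

Let $G_\Lambda$ be the two-point function of the model restricted to $\Lambda$, with free boundary
conditions. It is set to zero if an argument is not in $\Lambda$. By Griffiths' inequalities,
$G_\Lambda$ increases with $\Lambda$ and with the couplings, and
$G_\Lambda(x,y)\ge G_\Lambda(x,w)G_\Lambda(w,y)$. In particular, moving an argument to a
neighboring site of $\Lambda$ changes $G_\Lambda$ by a bounded factor.

The Simon--Lieb inequality \cite{S80,L80} states that, for $x\in B\subset\Lambda$,
\begin{equation}\label{SL}
G_\Lambda(x,y)\le G_B(x,y)+\sum_{w\in B,\ w'\in\Lambda\setminus B,\ w\sim w'}
J_{ww'}\,G_B(x,w)\,G_\Lambda(w',y).
\end{equation}
Taking $B=\Lambda\setminus I$ and using Griffiths' inequalities, we get
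\begin{equation}\label{remove}
G_\Lambda(x,y)-G_{\Lambda\setminus I}(x,y)\le C\sum_{w\in I}G_\Lambda(x,w)G_\Lambda(w,y).
\end{equation}
This also holds for $x\in I$, because of the term $w=x$.

A current on a finite set $\Lambda$ assigns an integer $n_e\ge0$ to each edge $e$ of $\Lambda$. Its
weight is $\prod_eJ_e^{n_e}/n_e!$, and its sources are the vertices at which the sum of the incident
$n_e$ is odd. Let $Z_\Lambda$ be the total weight of the sourceless currents. We denote by
$W^A_\Lambda$ the measure on currents with source set $A$ given by the weight divided by
$Z_\Lambda$. Its total mass is $\av{\prod_{x\in A}\sigma_x}_\Lambda$. Repeated points in a source
set cancel in pairs.

We write $W^{A,B}_{\Lambda,\Lambda'}=W^A_\Lambda\otimes W^B_{\Lambda'}$ for the product measure on
pairs $(n_1,n_2)$. Connections always refer to the edges on which $n_1+n_2>0$. For
$u,v\in\Lambda'\subset\Lambda$ and any function $F$ of $n_1+n_2$, the switching lemma
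\cite[Lemma 2.2]{ADS15} reads
\begin{equation}\label{switch}
W^{A,\emptyset}_{\Lambda,\Lambda'}\big[F\,;\,u\con v\text{ in }\Lambda'\big]
=W^{A\triangle uv,\,uv}_{\Lambda,\Lambda'}[F].
\end{equation}

In the next three formulas all quantities refer to the same set $\Lambda$. The fourth Ursell
function is $U_4(x,y,u,v)=-2W^{xu,yv}[u\con v]\le0$, and \cite{A82}
\begin{gather}
\av{\sigma_x\sigma_y;\sigma_u\sigma_v}=W^{xu,yv}[u\ncon v]+W^{xv,yu}[u\ncon v]
\le G(x,u)G(y,v)+G(x,v)G(y,u),\label{leb}\\
W^{xu,yv}[u\con v]\le\sum_wG(x,w)G(u,w)G(y,w)G(v,w).\label{tree}
\end{gather}
These are the Lebowitz inequality and the tree diagram bound. The Aizenman--Graham inequality
\cite{AG83} holds for arbitrary ferromagnetic pair couplings. We need it only up to a constant:
\begin{multline}\label{AG}
|U_4(x,y,u,v)|\le C\sum_{w\sim w'}\av{\sigma_x\sigma_y;\sigma_w\sigma_{w'}}\,G(u,w)G(v,w)\\
+C\,G(x,y)\big(G(x,u)G(x,v)+G(y,u)G(y,v)\big).
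\end{multline}
Arguments with currents are always carried out in a finite box. The resulting inequalities between
correlation functions pass to infinite volume by monotone or dominated convergence.

\subsection{The bulk theory}

Let $S(x)$ be the two-point function of the homogeneous model on $\Z^d$ with coupling $K$. By
\cite{DP25},
\begin{equation}\label{DP}
S(x)\le C[x]^{2-d}e^{-c|x|/\xi}\quad\text{for all }x,\qquad
S(x)\ge c[x]^{2-d}\quad\text{for }|x|\le c\xi.
\end{equation}
We also use the gradient estimate (see \cite[Section 5]{AD21})
\begin{equation}\label{grad}
|S(x+e_i)-S(x)|\le C[x]^{1-d}.
\end{equation}
To recall its proof, let $n$ be the modulus of the largest coordinate of $x$. The
Messager--Miracle-Sol\'e inequalities \cite{MMS77} reduce the claim to the gradient in the
direction of that coordinate. By the spectral representation, this gradient is at most
$S(ne_1)-S((n+1)e_1)\le CS(\lfloor n/2\rfloor e_1)/n$.

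The layer sums $g(z)=\sum_{x\in L_z}S(x)$ satisfy
\begin{equation}\label{g}
g(0)\le C\xi,\qquad g(z)\ge c\xi\ \ (|z|\le c\xi),\qquad 0\le g(z)-g(z+1)\le C\ \ (z\ge0).
\end{equation}
The first two bounds follow from \eqref{DP}. For the third, $g$ is decreasing and convex on
$z\ge0$ by the spectral representation. Moreover
$g(0)-g(1)=\int\hat g(p)(1-\cos p)\frac{dp}{2\pi}\le C$ by the infrared bound \cite{FSS76}.

\subsection{The image rule in the homogeneous half-space}

Let $x\mapsto x^*$ be the reflection in $L_0$. For $x_d,y_d\ge1$, the \emph{image propagator} is
\[
D(x,y)=S(x-y)-S(x-y^*)\ge0 .
\]
It is symmetric. From \eqref{grad} and \eqref{g} we get, for $x\in L_z$,
\begin{equation}\label{Dbounds}
D(x,y)\le Cz\,[x-y]^{1-d},\qquad \sum_{y\in L_{z'}}D(x,y)\le C\min\{z,z'\},\qquad
\sum_{y:\,y_d\ge1}D(x,y)\le Cz\xi .
\end{equation}
Indeed, the first two quantities are telescopic sums of $2\min\{x_d,y_d\}$ gradients, and the third
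equals $\sum_{j=1-z}^zg(j)$.

\begin{proposition}[Image rule]\label{image}
There is $C_0$ such that, for all large enough $a$, the two-point function of the homogeneous model
in $A=\{x:x_d>a\}$ satisfies
\begin{equation}\label{edge}
G_A(x,y)\le2D(x,y)+C_0\sum_{w\in A}D(x,w)\,w_d^{\,2-d}\,G_A(w,y),\qquad x,y\in A.
\end{equation}
\end{proposition}

The proof is in Appendix \ref{appA}. The mirror is placed at distance $a$ from the boundary of $A$,
and $1/a$ will serve as a small parameter.

Let $G^+$ be the two-point function in $\HH^+=\{x:x_d\ge1\}$, where all couplings equal $K$. For
$x\in L_z$ put $\varphi(z,z')=\sum_{y\in L_{z'}}G^+(x,y)$, which is symmetric in $z,z'$. Let
$\varphi(z)=\varphi(1,z)$.

\begin{proposition}\label{half}
We have
\begin{gather}
\varphi(z,z')\le C\min\{z,z'\},\qquad \sum_{z\ge1}\varphi(z)\le C\xi,\qquad
\varphi(z)\ge c\quad(1\le z\le c\xi),\label{phi}\\
G^+(x,u)\le C[x-u]^{1-d}\qquad(x\in\HH^+,\ u\in L_1).\label{poisson}
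\end{gather}
\end{proposition}

\begin{proof}
By \eqref{Dbounds} and $d\ge5$,
\begin{equation}\label{small}
\sum_{w\in A}D(x,w)\,w_d^{\,3-d}\le Cx_d\sum_{j>a}j^{3-d}\le\frac{Cx_d}a,\qquad
\sum_{w\in A}D(x,w)\,w_d^{\,2-d}\le\frac Ca .
\end{equation}
Let $Y\subset A$ be either a layer or all of $A$. Put
$M=\sup_{x\in A}x_d^{-1}\sum_{y\in Y}G_A(x,y)$, which is finite because $K<K_c$. Summing
\eqref{edge} over $y\in Y$ gives $M\le C+CM/a$ in the first case and $M\le C\xi+CM/a$ in the
second. We fix $a$ large, depending only on $d$. Since $A$ is a translate of $\HH^+$, the first two
bounds in \eqref{phi} follow.

Next fix $y\in L_{a+1}$ and let $M'=\sup_x[x-y]^{d-1}G_A(x,y)$, which is finite by \eqref{DP}. The
first term in \eqref{edge} is at most $Ca[x-y]^{1-d}$. By \eqref{small}, the sites $w$ with
$|w-y|\ge|x-y|/2$ contribute at most $CM'a^{-1}[x-y]^{1-d}$. For the other sites
$D(x,w)\le Cw_d[x-y]^{1-d}$, and by the bound on layer sums just proved,
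\[
\sum_{w\in A}w_d^{\,3-d}G_A(w,y)\le Ca\sum_{j>a}j^{3-d}\le C.
\]
Thus $M'\le Ca+CM'/a$, which gives \eqref{poisson} for $a$ large.

Finally, apply \eqref{SL} in $\Z^d$ with $B=\HH^+$, from a point of $L_z$ to a point of $L_0$, and
sum over the latter. This gives $g(z)\le K\varphi(z)g(0)$, and the last bound in \eqref{phi}
follows from \eqref{g}.
\end{proof}

\subsection{The theory with a surface coupling}

We return to the model \eqref{model} and abbreviate $\chi=\chi_{11}$. For $y\in L_z$ let
\[
\psi(z)=\sum_{x\in L_0}G(x,y),
\]
so that $\psi(0)=\chi$ and $\chi_1=\sum_z\psi(z)$. Inequality \eqref{SL} with $B=\HH^+$ gives the
decomposition
\begin{equation}\label{dec}
G(y,x)\le G^+(y,x)+K\sum_{u\in L_1}G^+(y,u)\,G(u-e_d,x),\qquad y\in\HH^+,\ x\in\HH,
\end{equation}
whose first term does not depend on $J$. Summing over $x\in L_0$ and using \eqref{phi}, we find
\begin{equation}\label{psiup}
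\psi(z)\le K\varphi(z)\chi\le C\chi\quad(z\ge1),\qquad \chi_1\le C\xi\chi .
\end{equation}

Let $\cD$ be the set of parameters $(K,J)$ in our range for which $\chi<\infty$, and put
$\nu=1/\chi$. By \eqref{dec} and \eqref{psiup}, $\sup_y\sum_xG(y,x)$ is finite on $\cD$. This has
the following standard consequences of \eqref{SL} and \eqref{leb}.
\begin{itemize}
\item The set $\cD$ is relatively open, and $\nu\to0$ as $J\uparrow J_c(K)$.
\item On $\cD$, the functions $G$ and $\chi$ are continuously differentiable, and their derivatives
are the corresponding sums of truncated correlations.
\item On $\cD$, the same state is obtained with periodic boundary conditions in the directions
parallel to the surface.
\end{itemize}

For $k\in[-\pi,\pi]^{d-1}$ let $\epsilon(k)=\sum_i(1-\cos k_i)$. Let $\hat G(k)$ be the operator on
$\ell^2(\{0,1,\dots\})$ with kernel $\sum_{x\in\Z^{d-1}}e^{ik\cdot x}G((0,z),(x,z'))$. Regard each
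column of $\HH$ as one vector-valued spin. The couplings inside a column then belong to the
single-site measure. Neighboring columns interact through a scalar product with weights at least
$K_c/2$. Hence the infrared bound of \cite{FSS76} applies, and on $\cD$
\begin{equation}\label{IR}
0\le\hat G(k)\le C/\epsilon(k)\qquad\text{as operators.}
\end{equation}

Write $\Gp(x)=G(0,(x,0))$ for $x\in\Z^{d-1}$. Its Fourier transform is $\hat G(k)_{00}$. Let
$p_s(x)\ge0$ be the random walk kernel on $\Z^{d-1}$ with Fourier transform $e^{-s\epsilon(k)}$.
We define
\[
U(s)=\sum_xp_s(x)\Gp(x),\qquad \Theta(s)=\int_s^\infty U(s')\,ds',\qquad
\Gamma(x)=\sum_{w\in\HH}G(0,w)G(w,(x,0)).
\]
The edge diagram mentioned in the introduction is
\begin{equation}\label{Theta}
\Theta:=\Theta(0)=\int\frac{\hat G(k)_{00}}{\epsilon(k)}\frac{dk}{(2\pi)^{d-1}}
\asymp\sum_{x\in\Z^{d-1}}\Gp(x)\,[x]^{3-d}.
\end{equation}
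The last relation is the usual estimate on the Green function of $\Z^{d-1}$.

\begin{lemma}\label{diag}
On $\cD$, the following bounds hold for $s\ge0$ and $x\ne0$:
\begin{gather}
c\le\Theta\le C\log(2+\chi),\label{crude}\\
\sum_{x'}p_s(x')\Gamma(x')\le C\Theta(s),\qquad
\sup_{y\in\HH}\sum_{w\in\HH}G(y,w)^2\le C\Theta,\label{bubble}\\
\Gp(x)\le CU(|x|^2).\label{point}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{crude} use $\Gp(0)=1$, the bound $\hat G(k)_{00}\le\min\{\chi,C/\epsilon(k)\}$, and
$d-1\ge4$.

By \eqref{IR}, $\hat\Gamma(k)=(\hat G(k)^2)_{00}\le C\hat G(k)_{00}/\epsilon(k)$. This gives the
first bound in \eqref{bubble}. With $s=0$ it gives the second one for $y\in L_0$. For $y\in\HH^+$,
\eqref{dec} and $G^+\le S$ imply
\[
\|G(y,\cdot)\|_2\le\|S\|_2+K\varphi(y_d)\|G(0,\cdot)\|_2 ,
\]
and $\|S\|_2\le C$ by \eqref{DP}.

The Messager--Miracle-Sol\'e inequalities hold for reflections in hyperplanes orthogonal to the
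surface. They give $\Gp(x)\le\Gp(x')$ whenever $|x'|\le|x|/d$. For $s=|x|^2$ these points $x'$ have
$p_s$-mass at least $c$, which proves \eqref{point}.
\end{proof}

\section{The flow of the surface mass}\label{sec3}

In this section we prove \eqref{flow}. We first obtain estimates that hold on all of $\cD$ and
involve $\Theta$. We then identify a region in which $\Theta$ is bounded.

\subsection{Penetration into the bulk}

The following bound reverses \eqref{psiup}.

\begin{proposition}\label{reverse}
On $\cD$, for all $z\ge1$, we have $\psi(z)\ge c\,\chi\,\varphi(z)^2/\Theta$. In particular,
\begin{equation}\label{psilow}
\psi(z)\ge c\,\chi/\Theta\qquad(0\le z\le c\xi).
\end{equation}
\end{proposition}

\begin{proof}
Fix $y\in L_z$. We work in a finite box $\Lambda\subset\HH$ with $\Lambda^+=\Lambda\cap\HH^+$, and
omit the box from the notation until the limit is taken. The first current lives on $\Lambda$ and
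the second on $\Lambda^+$. \emph{All connections in this proof are inside $\Lambda^+$.} Define
\[
\mu=\sum_{x\in L_0}W^{xy,\emptyset},\qquad N=\#\{u\in L_1:u\con y\}.
\]
Below, $x$ ranges over $L_0$, and $u,u'$ over $L_1$. By \eqref{switch},
\begin{equation}\label{moments}
\mu[1]=\sum_xG(x,y),\qquad \mu[N]=\sum_{x,u}G(x,u)G^+(u,y),\qquad
\mu[N^2]=\sum_{x,u,u'}W^{xu,uy}[u'\con u].
\end{equation}

To estimate the last sum, let $\cC$ be the cluster of $u'$. If $u\notin\cC$, then also
$y\notin\cC$, because $n_2$ connects $u$ to $y$. Fix $n_1$, the set $\cC$, and the values of $n_2$
on the edges that meet $\cC$. The remaining values of $n_2$ form an arbitrary current on
$\Lambda^+\setminus\cC$ with sources $u,y$. Therefore
\[
W^{xu,uy}[u\notin\cC]=W^{xu,\emptyset}\big[G_{\Lambda^+\setminus\cC}(u,y)\big].
\]
We subtract this from the total mass $W^{xu,\emptyset}[G^+(u,y)]$, and use \eqref{remove} and then
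\eqref{switch}:
\begin{align}
W^{xu,uy}[u'\con u]&\le C\sum_{w\in\Lambda^+}G^+(u,w)G^+(w,y)\,W^{xu,\emptyset}[w\con u']\notag\\
&=C\sum_{w\in\Lambda^+}G^+(u,w)G^+(w,y)G^+(u',w)\,\av{\sigma_x\sigma_u\sigma_{u'}\sigma_w}.
\label{second}
\end{align}
Since $U_4\le0$, the four-point function is at most the sum over its three pairings. We insert this
bound in $\mu[N]^2\le\mu[1]\mu[N^2]$ and let $\Lambda\uparrow\HH$. The result is
\begin{equation}\label{CS}
\psi(1)^2\varphi(z)^2\le C\psi(z)\sum_{w\in\HH^+}G^+(w,y)\,T(w),
\end{equation}
where
\[
T(w)=\sum_{u,u'}G^+(u,w)G^+(u',w)\big(2\psi(1)G(w,u')+\psi(w_d)G(u,u')\big).
\]

Identify $L_1$ with $\Z^{d-1}$. For $w\in L_j$ put
\[
t(j)=\sum_{u,u'}G^+(w,u)\,\Gp(u-u')\,G^+(u',w).
\]
Griffiths' inequalities give $G(u,u')\le C\Gp(u-u')$. Together with \eqref{dec} and $\Gp(0)=1$,
they also give $G(w,u')\le C\sum_{v\in L_1}G^+(w,v)\Gp(v-u')$. Since $\psi\le C\chi$ and
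$\sum_uG^+(u,w)=\varphi(j)\le C$, we obtain $T(w)\le C\chi\,t(j)$. By \eqref{phi}, the sum in
\eqref{CS} is therefore at most
\[
C\chi\sum_{j\ge1}\varphi(j,z)\,t(j)\le C\chi\sum_{j\ge1}j\,t(j).
\]

It remains to bound the last series. For $b\in\Z^{d-1}$, one of the two points $u$ and $u+b$ is at
horizontal distance at least $|b|/2$ from $w$. We bound the corresponding factor by
\eqref{poisson} and sum the other one:
\[
\sum_uG^+(w,u)G^+(w,u+b)\le C(j+|b|)^{1-d}.
\]
Since $\sum_{j\ge1}j(j+|b|)^{1-d}\le C[b]^{3-d}$, it follows from \eqref{Theta} that
$\sum_jj\,t(j)\le C\Theta$.

Finally, $\psi(1)\ge c\chi$ by Griffiths' inequalities. Thus \eqref{CS} gives
$\chi^2\varphi(z)^2\le C\psi(z)\chi\Theta$, which is the first claim. The second follows from
\eqref{phi}, and from $\Theta\ge c$ when $z=0$.
\end{proof}

\subsection{Differential inequalities}

\begin{proposition}\label{diff}
On $\cD$,
\begin{equation}\label{diffineq}
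0\le-\partial_J\nu\le2(d-1),\qquad -\partial_K\nu\le C\xi,\qquad
-(\partial_K+\partial_J)\nu\ge c\,\xi\,\Theta^{-3}-C\nu .
\end{equation}
\end{proposition}

\begin{proof}
The derivatives of $\chi$ are sums of $\sum_{y\in L_0}\av{\sigma_0\sigma_y;\sigma_u\sigma_v}$ over
the relevant edges $\{u,v\}$. By \eqref{leb} we have $0\le\partial_J\chi\le2(d-1)\chi^2$. By
\eqref{leb} and \eqref{psiup},
\[
\partial_K\chi\le C\sum_z\psi(z)^2\le C\xi\chi^2.
\]

Let $\Delta=(\partial_K+\partial_J)\chi$, which is the sum over all edges. Write
\[
\av{\sigma_0\sigma_y;\sigma_u\sigma_v}=G(0,u)G(y,v)+G(0,v)G(y,u)-|U_4(0,y,u,v)| .
\]
After summation over $y\in L_0$ and over the edges, the first two terms give at least
$\sum_z\psi(z)^2$. For the third we use \eqref{AG}, together with
$\sum_{u\sim v}G(u,w)G(v,w)\le C\Theta$, which follows from \eqref{bubble}. We obtain
\[
\Delta\ge\sum_z\psi(z)^2-C\Theta\Delta-C\Theta\chi .
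\]
By \eqref{psilow}, $\sum_z\psi(z)^2\ge c\,\xi\chi^2/\Theta^2$. Hence
$\Delta\ge c\,\xi\chi^2/\Theta^3-C\chi$, and we divide by $\chi^2$.
\end{proof}

\subsection{The improved infrared bound}

The next lemma converts a bound on the growth of $\chi$ as a function of $K$ into decay in space.

\begin{lemma}\label{improve}
Let $\theta\in\{\frac12,\frac34\}$, $(K,J)\in\cD$ and $K\ge3K_c/4$. Suppose that
$\chi(K-\delta,J)\le A\delta^{-\theta}$ for all $\delta\in(0,K_c/4]$. Then, at $(K,J)$,
\[
U(s)\le CA\,s^{\theta-(d-1)/2}\qquad(s\ge1).
\]
\end{lemma}

\begin{proof}
Put $q=(d-1)/2-\theta\ge5/4$ and $M=\sup_{s\ge1}s^qU(s)$. Since
$U(s)\le C\chi s^{-(d-1)/2}$, the number $M$ is finite. Moreover $\Theta(s)\le4Ms^{1-q}$ for
$s\ge1$, and by monotonicity this also holds at all smaller values of $K$.

By \eqref{leb}, $\partial_K\Gp(x)\le C\Gamma(x)$. So \eqref{bubble} gives
$\partial_KU(s)\le C\Theta(s)$. We integrate this from $K-\eta/s$ to $K$, where
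$0<\eta\le K_c/4$:
\[
U(s)\le C\chi(K-\eta/s,J)\,s^{-(d-1)/2}+\frac\eta s\,CMs^{1-q}
\le\big(CA\eta^{-\theta}+C\eta M\big)s^{-q}.
\]
Thus $M\le CA\eta^{-\theta}+C\eta M$, and it suffices to choose $\eta$ with $C\eta\le1/2$.
\end{proof}

For $K_0\in[3K_c/4,K_c)$, to be fixed, define
\[
\cR=\big\{(K,J)\in\cD:\ K\ge K_0,\ \ \chi\le\xi^{3/2}\big\}.
\]
On $\cR$ we have $\Theta\le C\log\xi$ by \eqref{crude}. Hence \eqref{diffineq} gives
\begin{equation}\label{withlogs}
-\partial_K\nu\ge c\,\xi(\log\xi)^{-3}-C\ge\xi^{2/3}\qquad\text{on }\cR,
\end{equation}
provided $K_0$ is close enough to $K_c$. We fix $K_0$, depending only on $d$, so that this holds,
so that $\xi(K_0)>1$, and so that the proof of Lemma \ref{exit} below applies. None of the
constants in these requirements depends on $K_0$.

\begin{proposition}\label{region}
If $(K,J)\in\cR$, then $(K',J)\in\cR$ for all $K'\in[K_0,K]$. Moreover, on $\cR$,
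\begin{equation}\label{onR}
U(s)\le Cs^{-5/4}\quad(s\ge1),\qquad \Theta\le C,\qquad -\partial_K\nu\asymp\xi .
\end{equation}
\end{proposition}

\begin{proof}
Fix $J$ and let $h(K)=\nu-\xi^{-3/2}$, so that $\cR$ is described by $h\ge0$. By
\eqref{withlogs},
\[
h'\le-\xi^{2/3}+\tfrac34\xi^{1/2}<0\qquad\text{wherever }h\ge0.
\]
So $h$ cannot pass from a negative value to a non-negative one as $K$ increases. This proves the
first claim.

Let $(K,J)\in\cR$. If $K-\delta\ge K_0$, the first claim gives
$\chi(K-\delta,J)\le(K_c-K+\delta)^{-3/4}\le\delta^{-3/4}$. Otherwise
$\chi(K-\delta,J)\le\chi(K_0,J)\le C$. Thus Lemma \ref{improve} applies with $\theta=3/4$ and
$A=C$. This gives the bound on $U$. Since $U\le1$, it also gives the bound on $\Theta$.

Now \eqref{diffineq} yields $c\xi-C\le-\partial_K\nu\le C\xi$. For bounded $\xi$, the required lower
bound is provided by \eqref{withlogs}.
\end{proof}

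\subsection{The derivative in the surface coupling}

\begin{proposition}\label{surf}
On $\cR$ we have $-\partial_J\nu\asymp1$.
\end{proposition}

\begin{proof}
The upper bound is in \eqref{diffineq}. By the symmetries of $L_0$, for any edge $\{u,v\}$ of
$L_0$,
\begin{equation}\label{dJ}
\partial_J\chi=(d-1)\sum_{x,y\in L_0}\av{\sigma_x\sigma_y;\sigma_u\sigma_v}.
\end{equation}
We bound this sum from below by separating the two sources $u$ and $v$.

Let $\eta>0$ be a small constant, chosen below. By \eqref{bubble} and \eqref{onR},
$\sum_bp_s(b)\Gamma(b)\le Cs^{-1/4}$. Taking $s$ large, we find $b\in L_0$ with
\[
\Gamma(b)\le\eta,\qquad m:=|b|\le m_\eta,
\]
where $m_\eta$ depends only on $\eta$ and $d$. Since $\Gamma(b)\ge G(0,b)$, we have $m\ge2$ if
$\eta$ is small. By symmetry, we may assume that the coordinates of $b$ are non-negative.

Choose a shortest path $0=w_0,w_1,\dots,w_m=b$ in $L_0$. Let $I=\{w_1,\dots,w_{m-1}\}$, and take
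$u=w_0$, $v=w_1$. In $W^{xu,yv}[u\ncon v]$, with $x,y\notin I$, we keep only the following
configurations: $n_2=1$ on the edges $\{w_j,w_{j+1}\}$ with $1\le j<m$, and both currents vanish
otherwise on the edges that meet $I$. Outside $I$, the two currents then have sources $\{x,0\}$ and
$\{y,b\}$, and $u\ncon v$ exactly when $0\ncon b$. Removing $I$ changes $Z_\Lambda$ by a factor of
at most $C^m$. Therefore, by \eqref{leb} and \eqref{tree},
\[
\av{\sigma_x\sigma_y;\sigma_u\sigma_v}\ge c^m\Big(G_{\HH\setminus I}(x,0)\,G_{\HH\setminus I}(y,b)
-\sum_wG(x,w)G(y,w)G(0,w)G(b,w)\Big).
\]
We sum over $x,y\in L_0\setminus I$ and use $\psi\le C\chi$. With
$X(w)=\sum_{x\in L_0}G_{\HH\setminus I}(x,w)$, this gives
\begin{equation}\label{split}
\partial_J\chi\ge c^m\big(X(0)X(b)-C\eta\chi^2\big).
\end{equation}It remains to bound $X(0)$ and $X(b)$ from below, uniformly in $m$. By \eqref{point} and
\eqref{onR}, $\Gp(x)\le C|x|^{-5/2}$. The point $-re_1$ is at distance $r+j$ from $w_j$. Hence
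\eqref{remove} gives
\[
X(-re_1)\ge\chi-C\chi\sum_{j\ge1}(r+j)^{-5/2}\ge\chi/2
\]
for a suitable $r$ that depends only on $d$. The segment from $0$ to $-re_1$ avoids $I$, so
Griffiths' inequalities give $X(0)\ge c\chi$. The same argument with $b+re_1$ gives
$X(b)\ge c\chi$. These constants do not depend on $\eta$. Choosing $\eta$ small in \eqref{split},
we conclude that $\partial_J\chi\ge c\chi^2$.
\end{proof}

\begin{remark}
For $d\ge6$, \eqref{IR} alone gives $U(s)\le Cs^{-3/2}$, so the last proof applies on all of $\cD$.
In these dimensions we therefore have $\chi_{11}\asymp(J_c(K)-J)^{-1}$ up to the surface critical
line, uniformly in $K$.
\end{remark}

\section{The critical line and the susceptibilities}\label{sec4}

We now integrate \eqref{flow}. The region $\cR$ stops short of the critical line, so we first show
that the remaining strip is negligible.

\subsection{The boundary of $\cR$}

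\begin{lemma}\label{exit}
Let $K\in[K_0,K_c)$, $J\ge K_c/2$ and $\tau=\xi(K)^{-9/4}$. If $(K,J)\notin\cR$, then
$J_c(K+\tau)\le J+\tau$.
\end{lemma}

\begin{proof}
Write $\xi=\xi(K)$, and note that $K+\tau<K_c$. Suppose that the conclusion fails. Then the segment
$(K+t,J+t)$, $0\le t\le\tau$, lies in $\cD$. On this segment $\nu\le\xi^{-3/2}$ and
$\xi(K+t)\ge\xi$. By \eqref{diffineq} and \eqref{crude},
\[
-\frac{d\nu}{dt}\ge\frac{c\,\xi}{\log^3(1/\nu)}-C\nu\ge\frac{c\,\xi}{2\log^3(1/\nu)}
\]
when $\xi$ is large, because $\nu\log^3(1/\nu)$ is bounded. It follows that
\[
\xi^{-9/4}=\tau\le\frac C\xi\int_0^{\xi^{-3/2}}\log^3(1/\nu)\,d\nu\le C\xi^{-5/2}\log^3\xi .
\]
This is false if $K_0$ is close enough to $K_c$.
\end{proof}

Let $K_c/2\le J<\Jsp$. If $K$ is so close to $K_c$ that $\tau<\Jsp-J$, then $(K,J)\in\cR$.
Otherwise Lemma \ref{exit} would give $\Jsp\le J_c(K+\tau)<\Jsp$. By Proposition \ref{region}, it
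follows that $(K,J)\in\cR$ for all $K\in[K_0,K_c)$. In the free state $\chi$ is continuous from
below in the couplings, by monotone convergence, so we may let $J\uparrow\Jsp$. We have proved that
\begin{equation}\label{rect}
[K_0,K_c)\times[K_c/2,\Jsp]\subset\cR .
\end{equation}

\subsection{Proof of Theorem \ref{main}}

\emph{The susceptibilities.} For $K_c/2\le J\le\Jsp$ let $\nu_*(J)=\lim_{K\uparrow K_c}\nu(K,J)$.
By \eqref{rect} and Propositions \ref{region} and \ref{surf},
\[
\nu(K,J)-\nu_*(J)\asymp\int_K^{K_c}\xi(K')\,dK'\asymp\xi^{-1},\qquad
\nu_*(J)-\nu_*(\Jsp)\asymp\Jsp-J .
\]
Since $\nu\to0$ as $J\uparrow J_c(K)$, the first bound in \eqref{diffineq} gives
\begin{equation}\label{lip}
\nu(K,J)\le2(d-1)\big(J_c(K)-J\big)\qquad\text{on }\cD .
\end{equation}
Taking $J=\Jsp$ and $K\uparrow K_c$, we find $\nu_*(\Jsp)=0$. Thus
\begin{equation}\label{nu}
\nu(K,J)\asymp\Jsp-J+\xi^{-1},
\end{equation}
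which is the first relation in \eqref{main2}. The second follows from \eqref{psiup},
\eqref{psilow} and $\Theta\le C$.

For $0\le J<K_c/2$, both sides of the first relation are of order one, and $\chi_1\le C\xi$ by
monotonicity in $J$. Griffiths' inequalities give $G(0,y)\ge cG^+(e_d,y)$, so $\chi_1\ge c\xi$ by
\eqref{phi}.

\medskip
\emph{The critical line.} By \eqref{lip} and \eqref{nu} at $J=\Jsp$, we have
$J_c(K)-\Jsp\ge c/\xi$.

For the upper bound let $K'=K_c-2(K_c-K)$, so that $\xi(K')=\xi/\sqrt2$. If $K$ is close enough to
$K_c$, then $K'\ge K_0$ and $\tau':=\xi(K')^{-9/4}\le\xi^{-2}=K-K'$. Let
$J_1=\sup\{J:(K',J)\in\cR\}$, which is at least $\Jsp$. Proposition \ref{surf} and \eqref{nu} give
\[
J_1-\Jsp\le C\nu(K',\Jsp)\le C/\xi .
\]
We apply Lemma \ref{exit} at $(K',J)$ and let $J\downarrow J_1$:
\[
J_c(K)\le J_c(K'+\tau')\le J_1+\tau'\le\Jsp+C/\xi .
\]
This proves \eqref{main1}.

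\medskip
\emph{The special point.} At $J=K$ the model is a translate of the homogeneous half-space. So
$\chi(K,K)=\varphi(1)\le C$, and \eqref{lip} gives $J_c(K)\ge K+c$. Hence $\Jsp>K_c$.

By \eqref{nu} and monotonicity, Lemma \ref{improve} applies at $(K,\Jsp)$ with $\theta=1/2$ and
$A=C$, for every $K\in[K_0,K_c)$. Together with \eqref{point}, it gives $\Gp(x)\le C|x|^{2-d}$
uniformly in $K$. Letting $K\uparrow K_c$ proves \eqref{main3}. \qed

\subsection{Proof of Theorem \ref{plane}}

Removing $L_0$ from $\Z^d$ leaves two copies of $\HH^+$, which are exchanged by a symmetry of the
model. Inequality \eqref{dec} holds as stated for $y\in\HH^+$ and $x\in\Z^d$, and its mirror image
holds in the other copy. Thus $\psi(z)=\psi(-z)$ satisfies \eqref{psiup}. The operator $\hat G(k)$
now acts on $\ell^2(\Z)$, and \eqref{IR} holds for the same reason as before. In the proof of
Proposition \ref{reverse} the second current still lives on the upper copy. The rest of Sections
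\ref{sec2}--\ref{sec4} is unchanged, except that sums over layers have twice as many terms.

The only exception is the proof that $\Jsp>K_c$. We still have $\Jsp\ge K_c$, but now
$\chi(K,K_c)\ge\chi(K,K)=g(0)\ge c\xi$. By \eqref{nu}, this forces $\Jsp=K_c$. \qed

\appendix
\section{Proof of the image rule}\label{appA}

We prove Proposition \ref{image}, adapting the argument of \cite[Section 2]{DP25}. Consider the
homogeneous model in a finite box $\Lambda\subset\Z^d$ that is symmetric under the reflection in
$L_0$. Until the last step, $S$, $D$ and $G_A$ denote finite volume quantities.

Given a current $n$, its \emph{folding} assigns the value $n_e+n_{e^*}$ to each edge $e$ with an
endpoint in $\HH^+$. Let $\Omega$ be the set of vertices of $\Lambda\cap\HH^+$ that are not
connected to $L_0$ by the folding. The switching lemma for reflected currents
\cite{ADTW19}, \cite[Section 2.2]{DP25} states that, for $B\subset\Lambda\cap\HH^+$ and
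$x\in\Lambda\cap\HH^+$,
\[
W^B[x\notin\Omega]=W^{B\triangle\{x,x^*\}}[x\notin\Omega].
\]
It holds on any subgraph that is symmetric under the reflection. For $B=\emptyset$ and for
$B=\{x,y\}$, the event on the right is automatic, because the two sources lie on opposite sides of
$L_0$. Hence
\begin{equation}\label{A1}
W^\emptyset[x\notin\Omega]=S(x,x^*),\qquad W^{xy}[x\in\Omega]=D(x,y).
\end{equation}

Given $\Omega$, the current vanishes on the edges that leave $\Omega$ and is unconstrained inside
$\Omega$. Moreover, if the sources are $x,y$ and $x\in\Omega$, then $y\in\Omega$. Therefore, for any
event $E$ determined by $\Omega$,
\begin{equation}\label{A2}
W^{xy}[x\in\Omega,\,E]=W^\emptyset\big[G_\Omega(x,y)\,;\,E\big].
\end{equation}

We claim that
\begin{equation}\label{A3}
W^\emptyset\big[G_\Omega(x,w)\,;\,w'\notin\Omega\big]=W^{xw}[x\in\Omega,\ w'\notin\Omega]
\le D(x,w)\,S(w',w'^*).
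\end{equation}
The identity is \eqref{A2}. For the inequality, condition on the cluster $\cC$ of $x$ in the
folding. On the event considered, $\cC$ contains $w$, does not contain $w'$, and does not meet
$L_0$. On the symmetric set $\Lambda\setminus(\cC\cup\cC^*)$ the current is sourceless. By
\eqref{A1} applied in that set, the conditional probability that $w'$ is connected to $L_0$ is
$G_{\Lambda\setminus(\cC\cup\cC^*)}(w',w'^*)\le S(w',w'^*)$. Summing over $\cC$ and using \eqref{A1}
once more proves \eqref{A3}.

Now let $x,y\in A$. If $x\in\Omega$, we apply \eqref{SL} in $A$ with $B=A\cap\Omega$, and use
$G_{A\cap\Omega}\le G_\Omega$. In all cases we obtain
\[
G_A(x,y)\le\mathbf 1_{x\notin\Omega}\,G_A(x,y)+G_\Omega(x,y)
+K\sum_{w,w'\in A,\ w\sim w'}G_\Omega(x,w)\,\mathbf 1_{w'\notin\Omega}\,G_A(w',y).
\]
We average with respect to the probability measure $W^\emptyset$, use \eqref{A1}--\eqref{A3}, and
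let $\Lambda\uparrow\Z^d$. The sum is dominated because $K<K_c$. The result is
\[
G_A(x,y)\le S(x-x^*)\,G_A(x,y)+D(x,y)
+K\sum_{w,w'\in A,\ w\sim w'}D(x,w)\,S(w'-w'^*)\,G_A(w',y).
\]
By \eqref{DP}, $S(x-x^*)\le1/2$ for $a$ large, and $S(w'-w'^*)\le Cw_d^{\,2-d}$. By Griffiths'
inequalities, $G_A(w',y)\le CG_A(w,y)$. These constants do not depend on $a$, and \eqref{edge}
follows. \qed

\end{document}
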